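\documentclass[10pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear,round]{natbib}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathsf D}
\newcommand{\V}{\mathcal V}
\newcommand{\dr}{\mathbf d}
\newcommand{\ip}[1]{\mathbf i_{#1}}
\newcommand{\lie}[1]{\mathfrak{#1}}
\DeclareMathOperator{\Dir}{Dir}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\erz}{span}
\newcommand{\Int}{\Dir_{\mathrm{int}}}

\begin{document}
\title{Integrable Dirac structures, their degenerations and the $h$-principle of Gromov}
\author{Claude}
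\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On every open manifold, the space of integrable Dirac structures is shown to be weakly homotopy equivalent to the space of all Lagrangian subbundles of the Pontryagin bundle, and hence to the orthogonal gauge group of the tangent bundle. This classifies integrable Dirac structures on open manifolds up to deformation, with no assumption on their singularities. The same equivalence is proved for circle invariant Dirac structures on the product of an arbitrary manifold with a circle.
\end{abstract}

\tableofcontents

\section{Introduction}

A \emph{Dirac structure} on a manifold $V$ is a Lagrangian subbundle of $TV\oplus T^*V$. It is \emph{integrable} if its sections are closed under the bracket of \cite{Courant}. Poisson structures, closed $2$-forms and foliations are the basic integrable examples. As in \cite{Jotz}, we keep integrability as a separate condition, so that there are two spaces
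\[\Int(V)\subseteq\Dir(V).\]
The larger one is a space of sections of a bundle with fiber $\operatorname O(n)$, where $n=\dim V$. The smaller one is the solution space of a nonlinear and in general overdetermined system of differential equations.

In the presence of a transitive symmetry, the difference between the two is algebraic. \cite{Jotz}, extending the theorem of \cite{Drinfeld}, describes the Dirac homogeneous spaces of an integrable Dirac Lie group by Lagrangian subspaces of its double, and the integrable ones by Lagrangian subalgebras. For a torus the difference disappears, since every translation invariant Dirac structure is integrable. Without symmetry one cannot hope for a list, but one can still ask which Dirac structures can be deformed to integrable ones, and when two integrable ones can be joined by a path of integrable ones.

\medskip

The classical special cases point in different directions. Poisson structures and closed $2$-forms can be scaled to zero, so they form contractible spaces. Foliations are obstructed: a plane field need not be homotopic to a foliation, even on an open manifold (\cite{Bott}), and foliations with homotopic tangent bundles need not be homotopic (see \cite{Hurder}). On an open manifold, a regular bivector field can be deformed to a regular Poisson structure exactly when its image can be deformed to a foliation (\cite{FF}).

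Much less is known for Dirac structures in general. \cite{AM} attach a Dixmier--Douady bundle to a Lagrangian subbundle. Small deformations of an integrable Dirac structure are governed by an $L_\infty$-algebra (see \cite{GMS}). The work closest to ours is \cite{Scott}, which describes the integrable Dirac structures in dimensions two and three and finds the path components of the space of even Dirac structures on an orientable surface. On a surface, however, integrability is automatic.

\medskip

In this paper we answer both questions, and their analogues for families, on all open manifolds. Our main result (Theorem \ref{main}) is the following.
\begin{quote}
\emph{If $V$ is open, the inclusion $\Int(V)\hookrightarrow\Dir(V)$ is a weak homotopy equivalence. The same holds for the $\T^k$-invariant Dirac structures on $M\times\T^k$, for every manifold $M$ and every $k\geq1$.}
\end{quote}
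When $M$ is a point, the second statement is the fact about tori recalled above. For $M$ closed, it implies that integrable Dirac structures on $M$ which are homotopic as subbundles become deformation equivalent after multiplication by one circle. We do not settle the case of a closed manifold without this extra factor.

The theorem of Gromov on open manifolds (\cite{Gromov}) does not apply here, because integrability is not an open condition. Nor do we try to modify a given integrable structure locally, since it may have arbitrary Poisson singularities. We use only three global operations: pullback by local diffeomorphisms, addition of closed $2$-forms, and scaling of covectors. We combine them into a path along which the Dirac structure converges smoothly while its Courant tensor tends to zero. The model is the zoom at a point of $\R^n$, whose limit is a Dirac homogeneous space of the translation group. The problem is to zoom in at many points simultaneously and to keep the limit smooth in between.

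Three known ideas enter the construction. The general position argument is a relative of the jiggling of \cite{Thurston}. Rapidly oscillating loops with prescribed mean come from convex integration (\cite{Gromov}). Flat vanishing along the walls of a cell decomposition is used by \cite{CM} to build Poisson structures, following an idea that they credit to Waldmann and Weinstein.

\paragraph{Outline of the paper}
Section \ref{gen} recalls what we need about Dirac structures and introduces degenerations. Degenerations transverse to a given family of Dirac structures are constructed in Section \ref{constr}. The main theorem is deduced in Section \ref{hp}. In Section \ref{appl} we apply it to the classification up to deformation, to foliations and to Dirac homogeneous spaces.

\paragraph{Notations and conventions}
Manifolds are smooth, second countable and without boundary. A manifold is \emph{open} if it has no compact component. Spaces of maps and of subbundles carry the topology of $C^\infty$-convergence on compact sets. Two integrable Dirac structures are \emph{deformation equivalent} if they lie in the same path component of $\Int(V)$. The letter $P$ denotes a closed Euclidean ball of parameters, possibly a point.

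\section{Generalities on Dirac structures and their degenerations}\label{gen}

\subsection{Dirac structures}

The Pontryagin bundle $\mathsf P_V=TV\oplus T^*V$ carries the pairing $\langle(v,\alpha),(w,\xi)\rangle=\alpha(w)+\xi(v)$ and the bracket
\[[(X,\alpha),(Y,\xi)]=([X,Y],\pounds_X\xi-\ip Y\dr\alpha).\]
A Dirac structure $\D$ is integrable if and only if its \emph{Courant tensor} $T_\D(d_1,d_2,d_3)=\langle[d_1,d_2],d_3\rangle$ vanishes (\cite{Courant}). This tensor depends continuously on the $1$-jet of $\D$.

The Courant tensor is preserved by pullbacks under local diffeomorphisms, and by the maps $(v,\alpha)\mapsto(v,\alpha+\ip v\Omega)$ with $\Omega$ a closed $2$-form. The map $(v,\alpha)\mapsto(v,c\alpha)$, with $c\ne0$ a constant, multiplies it by $c$.

Given a Riemannian metric, the assignment
\begin{equation}\label{gauge}
g\mapsto\bigl\{\bigl(v-gv,(v+gv)^\flat\bigr)\mid v\in TV\bigr\}
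\end{equation}
identifies the group $\Gamma(\operatorname O(TV))$ of orthogonal automorphisms of $TV$ with $\Dir(V)$, see \cite{Courant}. The identity corresponds to the zero Poisson structure.

\subsection{Forward images of Lagrangian subspaces}

Let $W$ and $W'$ be vector spaces of dimension $n$. Consider a linear map $R:W\to W'$, a form $\beta\in\bigwedge^2W^*$ and a Lagrangian subspace $D\subseteq W\oplus W^*$. For a subspace $K\subseteq W$, set $N(K,\beta)=\{(w,-\ip w\beta)\mid w\in K\}$. We say that $(R,\beta)$ is \emph{transverse} to $D$ if
\[D\cap N(\ker R,\beta)=0.\]
This is automatic if $R$ is invertible. Define
\[(R,\beta)_*D=\{(Rw,\alpha)\mid (w,R^*\alpha-\ip w\beta)\in D\}\subseteq W'\oplus W'^*.\]

\begin{lemma}\label{linear}
Transversality is an open condition on $(R,\beta,D)$. Where it holds, $(R,\beta)_*D$ is Lagrangian and the lift
\[(R,\beta)_*D\to D,\qquad (Rw,\alpha)\mapsto(w,R^*\alpha-\ip w\beta)\]
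is well defined. Both depend smoothly on $(R,\beta,D)$.
\end{lemma}

\begin{proof}
The orthogonal of the image of $(w,\alpha)\mapsto(w,R^*\alpha-\ip w\beta)$ is $N(\ker R,\beta)$. Transversality thus says that the induced map $W\oplus W'^*\to(W\oplus W^*)/D$ is onto. This is an open condition, and the kernel then has dimension $n$ and varies smoothly. On this kernel, the map $(w,\alpha)\mapsto(Rw,\alpha)$ is injective, again by transversality. Its image is isotropic because $\alpha(Rw)=(R^*\alpha-\ip w\beta)(w)=0$.
\end{proof}

\subsection{Degenerations}

Let $V$ be embedded in $\R^m$. A linear map $\Gamma:T_xV\to\R^m$ defines a $2$-form on $T_xV$ by
\[\beta_\Gamma(w,w')=\Gamma w\cdot w'-\Gamma w'\cdot w.\]
We extend linear maps defined on $T_xV$ by zero on the normal space, so that they can be compared for different points $x$.

\begin{definition}
A \emph{degeneration} of $V$ is a family of local diffeomorphisms $\psi_\sigma:V\to V$ and of smooth maps $G_\sigma:V\to\R^m$, depending continuously on $(\sigma,p)\in(0,1]\times P$, with the following properties.
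\begin{enumerate}
\item $\psi_1=\Id$ and $G_1=0$.
\item The three families
\[\psi_\sigma,\qquad R_\sigma=\sigma^2(\dr\psi_\sigma)^{-1},\qquad\Gamma_\sigma=\dr G_\sigma\circ(\dr\psi_\sigma)^{-1}\]
of smooth maps on $V$ extend continuously to $[0,1]\times P$.
\end{enumerate}
It is \emph{transverse} at $u\in V$ to a continuous family $(\D_p)_{p\in P}$ of Dirac structures if $(R_0(u),\beta_{\Gamma_0(u)})$ is transverse to $\D_p(\psi_0(u))$ for all $p\in P$.
\end{definition}

We omit the dependence on $p$ from the notation when no confusion can arise.

\begin{proposition}\label{limit}
The set $U$ of points at which a degeneration is transverse to $(\D_p)$ is open. The formula
\[\D_p^\sigma(u)=\bigl(R_\sigma(u),\beta_{\Gamma_\sigma(u)}\bigr)_*\D_p(\psi_\sigma(u))\]
defines a continuous map $[0,1]\times P\to\Dir(U)$ such that
\begin{enumerate}
\item $\D^1_p=\D_p|_U$,
\item $\D_p^0$ is integrable for every $p$,
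\item if $\D_p$ is integrable, then $\D_p^\sigma$ is integrable for every $\sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Openness and continuity follow from Lemma \ref{linear} and the compactness of $P$. The first claim is clear.

Let $\sigma>0$ and write $\beta=\beta_{\Gamma_\sigma}$. The closed form $\Omega=\sum_{a=1}^m\dr G_\sigma^a\wedge\dr\psi_\sigma^a$ satisfies $\Omega(v,v')=\beta(\dr\psi_\sigma v,\dr\psi_\sigma v')$. The element of $\D^\sigma$ with lift $(w,\xi)\in\D$ is
\[\Bigl(v,\ \sigma^{-4}\bigl((\dr\psi_\sigma)^*(\sigma^2\xi)+\ip v\Omega\bigr)\Bigr),\qquad\text{where }\dr\psi_\sigma v=\sigma^2w.\]
It is obtained from $\sigma^2(w,\xi)$ by pulling back, adding $\Omega$, and multiplying the covector by $\sigma^{-4}$. Hence, if $d_1,d_2,d_3\in\D^\sigma(u)$ have the lifts $\tilde d_1,\tilde d_2,\tilde d_3$, then
\begin{equation}\label{tensor}
T_{\D^\sigma}(d_1,d_2,d_3)=\sigma^{2}\,T_\D(\tilde d_1,\tilde d_2,\tilde d_3).
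\end{equation}
Both $\D^\sigma$ and the lift converge smoothly as $\sigma\to0$, so \eqref{tensor} holds for $\sigma=0$ as well. This yields the two remaining claims.
\end{proof}

\begin{example}
On $V=\R^n$, take $\psi_\sigma(u)=\sigma^2u$ and $G_\sigma=0$. Then $R_\sigma=\Id$, and $\D^0$ is the translation invariant Dirac structure with value $\D(0)$.
\end{example}

\section{Construction of transverse degenerations}\label{constr}

We fix the following data for the whole section.
\begin{itemize}
\item A manifold $V=M\times\R^k$ of dimension $n$, with $k\geq0$. We identify $M$ with $M\times\{0\}$, and we view functions on $M$ as translation invariant functions on $V$.
\item A continuous family $(\D_p)_{p\in P}$ of $\R^k$-invariant Dirac structures on $V$.
\item A smooth triangulation of $M$ and a subcomplex $A$ with $\dim A\leq n-1$.
\end{itemize}
Embed $M$ properly in $\R^{m-k}$, so that $V\subseteq\R^m$. Let $\Pi$ be the product of the normal retraction of a tubular neighborhood of $M$ with the identity of $\R^k$. Our aim is a degeneration that is transverse to $(\D_p)$ along $A$.

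\subsection{Cubical coordinates and frames}

Let $\V$ be the set of vertices and $\St_i$ the closed star of $i\in\V$. For $u\in M$, let $\V(u)$ be the finite set of those $i$ with $u\in\St_i$. If $\tau_i$ are the barycentric coordinates, set
\[x_i=\tau_i/\max_j\tau_j.\]
The function $x_i$ is locally Lipschitz and has support $\St_i$.

The map $x=(x_i)$ takes values in the space $\R^{(\V)}$ of finitely supported families. It identifies $M$ with a union of faces of the unit cube, on each of which $x^{-1}$ is a smooth embedding. We call these faces, and their preimages in $M$, the \emph{cubes}. They subdivide the simplices, so $A$ is a union of cubes of dimension at most $n-1$.

There is a map $F:\R^{(\V)}\to\R^m$, smooth on every finite dimensional coordinate subspace, with $F\circ x=\Id_M$. Indeed, near a point of $x(M)$, let $C_1,\dots,C_l$ be the cubes containing this point, and suppose that a smooth map agrees with $x^{-1}$ on $C_1,\dots,C_{j-1}$. Extend its error on $C_j$ smoothly to the affine span of $C_j$, and compose with the orthogonal projection onto this span. The projection sends $C_i$ into $C_i\cap C_j$. Subtracting the result therefore corrects the map on $C_j$ without changing it on the earlier cubes. Finally, patch these local extensions with a partition of unity. It can be chosen to have, for each vertex $i$, finitely many members, supported in $\{x_i>1/2\}$ and depending only on the coordinates of the vertices of $\St_i$.

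Set $X_j=(\partial_jF)\circ x$. If $0<x_j(u)<1$, then $x_j$ is one of the free coordinates of every cube through $u$. On the open set $\{0<x_j<1\}$, the map $X_j$ is thus a continuous vector field tangent to all cubes, and $\dr x_i(X_j)=\delta_{ij}$ almost everywhere.

We will choose numbers $\varepsilon_i\in(0,1/4)$ and smooth functions $y_i$ with $|y_i-x_i|<\varepsilon_i/2$. Given these, define
\[I(u)=\{i\mid\varepsilon_i\leq y_i(u)\leq1-\varepsilon_i\},\qquad
z_i(u)=\int_{-\infty}^{y_i(u)}\mathbf 1_{[\varepsilon_i,1-\varepsilon_i]}(y)\,dy.\]
Then $|z_i-x_i|\leq3\varepsilon_i$, and $z_i$ vanishes wherever $x_i$ does. The set $\{u\mid i\in I(u)\}$ is a compact subset of $\{0<x_i<1\}$.

\begin{definition}
A \emph{frame} at $u\in M$ consists of a point $q\in\R^m$ and of triples $(f_i,b_i,r_i)\in\R^m\times\R^m\times[0,1]$, $i\in\V(u)$, with $r_i=0$ for $i\notin I(u)$. Given a positive function $\eta$ on $M$, the frame is \emph{admissible} if
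\[|q-u|<\eta(u)\qquad\text{and}\qquad|f_i-X_i(u)|<\eta(u)\quad\text{for all }i\in I(u).\]
\end{definition}

\begin{lemma}\label{coord}
One can choose $\varepsilon_i$, $y_i$ and a continuous function $\eta>0$ so that the following holds for all $u\in M$.
\begin{enumerate}
\item Frames with $q=F(z(u))$ and $f_i=\partial_iF(z(u))$ are admissible.
\item The differentials $\dr y_i$, $i\in I(u)$, are linearly independent at $u$ on every cube containing $u$.
\item For an admissible frame, $J=\dr\Pi_q$ is defined. For each $w\in T_{\Pi(q)}V$, the system
\begin{equation}\label{system}
J\Bigl(v+\sum_ic_if_i\Bigr)=w,\qquad(1-r_i)c_i=r_i\,\dr y_i(v)\quad(i\in\V(u))
\end{equation}
has a unique solution $(v,c)\in T_uV\times\R^{\V(u)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We take for $y_i$ a mollification of $x_i$, made in finitely many charts. All sufficiently fine mollifications satisfy a common bound $|\dr y_i|\leq L_i$. Since $X_j$ is continuous, $\dr y_i(X_j)$ tends to $\delta_{ij}$ uniformly on compact subsets of $\{0<x_j<1\}$.

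First choose $\eta$ so small that $2L_i\eta(u)<1/(4|\V(u)|)$ for $i\in\V(u)$. Require also that, for $|q-u|<\eta(u)$, the map $J$ is defined and invertible on $T_uV$, and that the projection $(J|_{T_uV})^{-1}J$ has norm at most $2$. Next choose the $\varepsilon_i$ so small that the first claim holds. Finally choose the $y_i$ so that $|y_i-x_i|<\varepsilon_i/2$ and
\[|\dr y_i(X_j(u))-\delta_{ij}|<\frac1{4|\V(u)|}\qquad\text{for }i,j\in I(u).\]
By local finiteness, each step imposes finitely many conditions on each vertex. The last inequality gives the second claim.

The system \eqref{system} is square, so it suffices to consider $w=0$. Then $c_i=0$ for $i\notin I(u)$, and $v=-\sum_jc_jf'_j$ with $f'_j=(J|_{T_uV})^{-1}Jf_j$. Hence
\[c_i=-r_i\sum_{j\in I(u)}\bigl(\dr y_i(f_j')-\delta_{ij}\bigr)c_j\qquad\text{for }i\in I(u).\]
As $|f'_j-X_j(u)|<2\eta(u)$, each coefficient on the right is smaller than $1/(2|\V(u)|)$ in absolute value. Thus $c=0$ and $v=0$.
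\end{proof}

We fix these choices. An admissible frame defines linear maps $R$ and $\Gamma$ on $T_{\Pi(q)}V$ by
\[Rw=v,\qquad\Gamma w=\sum_ic_ib_i,\]
where $(v,c)$ solves \eqref{system}. They are smooth functions of $u$ and of the frame, \emph{also where some $r_i$ equal $1$}. They do not involve the indices with $r_i=0$.

If all $r_i$ are smaller than $1$ and $t_i=r_i/(1-r_i)$, then $R$ is invertible and
\begin{equation}\label{finite}
R^{-1}=J\Bigl(\Id+\sum_it_if_i\,\dr y_i\Bigr),\qquad\Gamma R^{-1}=\sum_it_ib_i\,\dr y_i.
\end{equation}
In general, the vectors $Jf_i$ with $r_i=1$ form a basis of $\ker R$. For a subset $S\subseteq\{i\mid r_i=1\}$ we write
\[N_S=N\bigl(\erz\{Jf_i\mid i\in S\},\beta_\Gamma\bigr).\]
For fixed $S$, this space has dimension $|S|$ and depends continuously on $u$ and on the frame.

\subsection{Profiles in general position}

Call a smooth function $g\geq0$ \emph{tame} if, for every $\kappa\in(0,1)$, each derivative of $g$ is locally bounded by a constant times $g^{1-\kappa}$. Positive functions are tame, and so are sums and products of tame functions. Set $E(t)=e^{-1/t}$ for $t>0$ and $E(t)=0$ for $t\leq0$. Then $E\circ h$ is tame for every smooth $h$.

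Let $\V_j$ be the set of vertices of $\St_j$, and set $Z_j=[0,1]^{\V_j}\times P$. If $u\in\St_j$, then $z(u)$ is supported in $\V_j$, so that $(z(u),p)\in Z_j$.

\begin{definition}
A \emph{profile} for the vertex $j$ consists of
\begin{enumerate}
\item finitely many vectors $e_{j,\alpha}\in\R^m\times\R^m$ and smooth functions $h_{j,\alpha}$ on a neighborhood of $Z_j$, such that the sets $\{h_{j,\alpha}>0\}$ cover this neighborhood,
\item pairwise disjoint closed intervals $W_{j,\alpha}^\pm\subset(0,1)$ of positive length, called \emph{walls},
\item smooth maps $\bar r_j:[0,1]\to[0,1]$ and $\bar e_j:[0,1]\to\R^m\times\R^m$ that vanish near $0$ and $1$.
\end{enumerate}
We require that $\bar e_j=\pm e_{j,\alpha}$ on $W^\pm_{j,\alpha}$, and that $1-\bar r_j$ is tame and vanishes exactly on the walls.
\end{definition}

For any choice of walls, a suitable $\bar r_j$ is $E(g_2)/(E(g_1)+E(g_2))$. Here $g_1\leq0$ exactly on the walls, and $g_2$ is positive on the walls and negative near $0$ and $1$.

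A \emph{configuration} is a triple $(u,p,s)$ with $u\in A$, $p\in P$ and $s=(s_i)\in[0,1]^\V$, such that $s_i=0$ for $i\notin I(u)$. Given profiles, its frame is
\begin{equation}\label{config}
q=F(z(u)),\qquad(f_i,b_i)=\bigl(\partial_iF(z(u)),0\bigr)+\bar e_i(s_i),\qquad r_i=\bar r_i(s_i).
\end{equation}
The vertex $i$ is \emph{active} if, for some $\alpha$, we have $s_i\in W^+_{i,\alpha}\cup W^-_{i,\alpha}$ and $h_{i,\alpha}(z(u),p)\geq0$. This is a closed condition on the configuration.

The next proposition is the only place where the bound on $\dim A$ is used.

\begin{proposition}\label{general}
There exist profiles for all vertices such that the frames \eqref{config} are admissible, for all $u\in M$, and such that
\begin{equation}\label{trans}
\D_p(\Pi(q))\cap N_S=0
\end{equation}
for every configuration, where $S$ is its set of active vertices.
\end{proposition}

\begin{proof}
Enumerate the vertices and choose their profiles one after the other. For a vertex that has not been treated yet, use the provisional data $\bar r(s)=s$ and $\bar e=0$, with no walls. Such a vertex is never active. At the start, the assertion therefore holds by Lemma \ref{coord}. We show that it can be preserved when the next vertex $j$ is treated. This suffices, because each configuration involves finitely many vertices.

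Configurations with $j\notin I(u)$ have $r_j=0$ and are not affected. The others form a compact set $\mathcal C$. For $e\in\R^m\times\R^m$, let the \emph{$e$-frame} of a configuration in $\mathcal C$ be its frame with $e$ added to $(f_j,b_j)$. Since activity is a closed condition, compactness yields an open ball $B$ around $0$ such that all $e$-frames with $e\in B$ are admissible and satisfy \eqref{trans}. After shrinking $B$, admissibility holds at all $u\in M$ with $j\in I(u)$.

Say that $e\in B$ is \emph{good} for $(z,p)\in Z_j$ if
\[\D_p(\Pi(q))\cap N_{S\cup\{j\}}=0\]
for the $e$-frame of each $(u,p,s)\in\mathcal C$ with $z(u)=z$ and $s_j=1$. We claim that, for fixed $(z,p)$, almost every $e\in B$ is good.

The point $q$, the map $J$, the space $W=T_{\Pi(q)}V$ and the Lagrangian subspace $D=\D_p(\Pi(q))$ are determined by $(z,p)$. If $e$ is not good, there are a configuration as above and a vector
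\[w=\sum_{i\in S\cup\{j\}}c_iJf_i\neq0\qquad\text{with}\qquad(w,-\ip w\beta_\Gamma)\in D.\]
By \eqref{trans} we have $c_j\ne0$, so we may assume that $c_j=1$.

Fix the sets $I=I(u)$ and $S$, the open cube of $A$ containing $u$, and the wall containing $s_i$ for each $i\in S$. There are finitely many such choices. Besides $e$, the element $(w,-\ip w\beta_\Gamma)$ then depends smoothly on the following parameters.
\begin{itemize}
\item The point $u$. The values $y_i(u)=z_i+\varepsilon_i$, $i\in I$, are prescribed. By Lemma \ref{coord}, $u$ lies in a submanifold of dimension at most $n-1-|I|$.
\item The numbers $s_i$ for $i\in I\setminus(S\cup\{j\})$ and the numbers $c_i$ for $i\in S$. There are $|I|-1$ of them.
\end{itemize}
These are at most $n-2$ parameters in total.

The element $(w,-\ip w\beta_\Gamma)$ lies in the manifold
\[Q=\{(w,\xi)\in W\oplus W^*\mid w\neq0,\ \xi(w)=0\}\]
of dimension $2n-1$. The submanifold $D\cap Q$ is empty or has codimension $n-1$.

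As a function of $e$ alone, the map to $Q$ is a submersion. Indeed, varying $f_j$ moves $w$ in any direction, because $J$ is onto. For the fiber directions, let $c(w')$ denote the $c$-part of the solution of \eqref{system} for $w'\in W$. It does not depend on the $b_i$, and the solution for $w$ itself is $(0,c)$. We get
\[(\ip w\beta_\Gamma)(w')=\sum_ic_i\,(b_i\cdot w')-\sum_ic_i(w')\,(b_i\cdot w).\]
Adding to $b_j$ a vector $b\in W$ orthogonal to $w$ thus keeps $w$ fixed and adds $b^\flat$ to $\ip w\beta_\Gamma$. This gives all directions tangent to the fiber of $Q$ over $w$.

Consequently, the preimage of $D\cap Q$ has dimension at most
\[\dim B+(n-2)-(n-1)<\dim B.\]
Its projection to $B$ has measure zero, which proves the claim.

In particular, for each $(z,p)$ there is a vector $e$ such that both $e$ and $-e$ are good. A given vector is good on an open subset of $Z_j$, because the configurations for which it fails form a closed subset of $\mathcal C$. By compactness of $Z_j$, we find finitely many $e_{j,\alpha}$ and $h_{j,\alpha}$ such that the sets $\{h_{j,\alpha}>0\}$ cover $Z_j$ and $\pm e_{j,\alpha}$ are good on $Z_j\cap\{h_{j,\alpha}\geq0\}$. Complete these data to a profile, with $\bar e_j$ taking values in $B$.

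The frame of a new configuration with $j\in I(u)$ is the $\bar e_j(s_j)$-frame of the old configuration in which $s_j$ is replaced by $\bar r_j(s_j)$. If $j$ is not active, \eqref{trans} holds by the choice of $B$. If $j$ is active, it holds because $\bar r_j(s_j)=1$ and $\bar e_j(s_j)$ is good.
\end{proof}

\subsection{The degeneration defined by the profiles}

Fix profiles as in Proposition \ref{general}. For each vertex $i$ we will choose a large integer $\ell_i$ and then a small number $\lambda_i\in(0,1]$. We drop the index $i$ until the end of the next proof.

Choose tame functions $\varphi_\alpha^\pm(s)$ with support in $W^\pm_\alpha$ and integral $1/2$. Choose also tame functions $\omega_\alpha(s)$ that are positive on $W_\alpha^+\cup W_\alpha^-$ and vanish on the other walls. Define two tame functions of $(s,z,p)$ by
\[\gamma=\sum_\alpha\frac{E(h_\alpha)}{\sum_{\alpha'}E(h_{\alpha'})}\,(\varphi_\alpha^++\varphi_\alpha^-),\qquad
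\rho=1-\bar r+\frac1\ell\sum_\alpha\omega_\alpha\,E(-h_\alpha).\]
The function $\rho$ vanishes exactly where $s\in W_\alpha^+\cup W_\alpha^-$ and $h_\alpha(z,p)\geq0$ for some $\alpha$. In particular, $\gamma>0$ implies $\rho=0$ and $\bar r=1$. Moreover, for all $(z,p)$,
\begin{equation}\label{mean}
\int_0^1\gamma\,ds=1,\qquad\int_0^1\gamma\,\bar e\,ds=0.
\end{equation}
For $\sigma\in(0,1]$, set
\[\theta_\sigma=\gamma+\frac{\sigma^2\bar r}{\rho+\sigma/\lambda},\qquad
t_\sigma=\frac{1-\sigma^2}{\sigma^2}\,\theta_\sigma,\qquad
r_\sigma=\frac{t_\sigma}{1+t_\sigma}.\]
These three functions vanish for $s$ near $0$ and $1$.

\begin{lemma}\label{speed}
As $\sigma\to0$, we have smooth convergence
\[\theta_\sigma\to\theta_0:=\gamma,\qquad r_\sigma\to r_0:=\frac{\bar r}{\bar r+\rho}.\]
The difference $\theta_\sigma-\gamma$ and its first derivatives in $z$ are $O(\lambda)$, uniformly in $\sigma\in[0,1]$.
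\end{lemma}

\begin{proof}
If $g$ is tame and $c>0$, then $\sigma^2/(g+c\sigma)$ tends smoothly to $0$. Indeed, each of its derivatives is a linear combination of terms $\sigma^2g_1\cdots g_d/(g+c\sigma)^{d+1}$, where the $g_l$ are derivatives of $g$. Such a term is locally $O(\sigma^{1-d\kappa})$ for every $\kappa\in(0,1)$. Taking $g=\rho$ gives the first limit.

The open sets $\{\rho>0\}$ and $\{\bar r>0\}$ cover the domain. On the first one, $\gamma=0$ and $t_\sigma\to\bar r/\rho$. On the second one, we have
\[\frac{\sigma^2}{\theta_\sigma}=\frac1{\bar r}\Bigl(\rho+\frac{\sigma^2}{\gamma+\lambda\sigma}\Bigr),\]
as one checks separately for $\gamma=0$ and for $\gamma>0$. Taking $g=\gamma$, we get $1/t_\sigma\to\rho/\bar r$ there. This proves the second limit.

Finally, $0\leq\theta_\sigma-\gamma\leq\lambda\sigma$ and $|\partial_z(\theta_\sigma-\gamma)|\leq\lambda^2|\partial_z\rho|$.
\end{proof}

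We now run $\ell_i$ times through the $i$-th profile while $y_i$ crosses $[\varepsilon_i,1-\varepsilon_i]$. For $y$ in this interval, let $s_i(y)$ be the fractional part of $\ell_i(y-\varepsilon_i)/(1-2\varepsilon_i)$, and let $s_i(y)=0$ otherwise. For $\sigma\in[0,1]$, define the smooth functions
\begin{align*}
\Psi_{i,\sigma}(y,z,p)&=\int_{-\infty}^y\theta_{i,\sigma}(s_i(y'),z,p)\,dy',\\
\Theta_{i,\sigma}(y,z,p)&=\int_{-\infty}^y\theta_{i,\sigma}(s_i(y'),z,p)\,\bar e_i(s_i(y'))\,dy'.
\end{align*}
We have
\begin{equation}\label{est}
\Psi_{i,\sigma}(y_i(u),z,p)-z_i(u),\quad\partial_z\Psi_{i,\sigma},\quad\Theta_{i,\sigma},\quad\partial_z\Theta_{i,\sigma}\quad=\quad O(1/\ell_i),
\end{equation}
with constants depending only on the functions $\gamma_i$ and $\bar e_i$. For $\sigma=0$, this holds because complete periods do not contribute to these four expressions, by \eqref{mean}. By Lemma \ref{speed}, it holds for all $\sigma\in[0,1]$ once $\lambda_i$ is small enough in terms of $\ell_i$. We always choose $\lambda_i$ in this way.

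\begin{proposition}\label{exist}
There is a degeneration of $V$ that is transverse to $(\D_p)$ at all points of $A$ and satisfies
\begin{equation}\label{equiv}
\psi_\sigma(u+a)=\psi_\sigma(u)+\sigma^2a,\qquad G_\sigma(u+a)=G_\sigma(u)\qquad\text{for all }a\in\R^k.
\end{equation}
\end{proposition}

\begin{proof}
Each requirement below concerns one vertex or one compact simplex, and holds as soon as finitely many of the $\ell_i$ exceed some bound. Each vertex is subject to finitely many such requirements, so all of them can be met together.

Consider first the equations
\begin{equation}\label{fixed}
\zeta_i=\Psi_{i,\sigma}(y_i(u),\zeta,p),\qquad i\in\V.
\end{equation}
The right hand side vanishes if $x_i(u)=0$, so this is a finite system locally in $u$. For large $\ell_i$, it is by \eqref{est} the fixed point equation of a contraction of a unit cube. By the implicit function theorem, its solution $\zeta$ is a smooth function of $u$, which depends continuously on $(\sigma,p)\in[0,1]\times P$. It satisfies $\zeta_i=z_i(u)+O(1/\ell_i)$.

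Define $\Phi_\sigma,H_\sigma:M\to\R^m$ by
\[(\Phi_\sigma,H_\sigma)=(F(\zeta),0)+\sum_i\Theta_{i,\sigma}(y_i,\zeta,p).\]
Differentiating \eqref{fixed} gives $\dr\zeta=(\Id-\partial_z\Psi)^{-1}(\theta_{i,\sigma}\,\dr y_i)_i$. Therefore
\begin{equation}\label{diff}
\dr(\Phi_\sigma,H_\sigma)=\sum_i\theta_{i,\sigma}\,(f_i,b_i)\,\dr y_i,
\end{equation}
where $(f_i,b_i)$ is the sum of $\bar e_i(s_i)$ and of the $i$-th column of the matrix
\[\Bigl((\partial_zF,0)+\sum_l\partial_z\Theta_{l,\sigma}\Bigr)(\Id-\partial_z\Psi)^{-1}.\]
Here and below, everything is evaluated at $y_i=y_i(u)$, $s_i=s_i(y_i(u))$ and $z=\zeta$.

On $V$, set
\[q_\sigma(u)=(1-\sigma^2)\Phi_\sigma(u)+\sigma^2u,\qquad\psi_\sigma=\Pi\circ q_\sigma,\qquad G_\sigma=(1-\sigma^2)H_\sigma.\]
For $u\in M$, consider the frame $\mathcal F_\sigma(u,p)$ given by $q_\sigma(u)$ and the triples $(f_i,b_i,r_{i,\sigma})$. By \eqref{est}, the differences
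\begin{equation}\label{close}
\Phi_\sigma(u)-F(z(u))\qquad\text{and}\qquad(f_i,b_i)-\bigl(\partial_iF(z(u)),0\bigr)-\bar e_i(s_i)
\end{equation}
tend to zero on each simplex, uniformly in $(\sigma,p)$, as the relevant $\ell_i$ tend to infinity. The point $q_\sigma(u)$ lies on the segment from $\Phi_\sigma(u)$ to $u$. Hence all frames $\mathcal F_\sigma(u,p)$ are admissible for large $\ell_i$. In particular, $\psi_\sigma$ is defined on $V$. It is clear that $\psi_1=\Id$, $G_1=0$, and that \eqref{equiv} holds.

For $\sigma>0$, formula \eqref{diff} gives
\[\dr\psi_\sigma=\sigma^2J\Bigl(\Id+\sum_it_{i,\sigma}f_i\,\dr y_i\Bigr),\qquad
\dr G_\sigma=\sigma^2\sum_it_{i,\sigma}b_i\,\dr y_i.\]
Comparing with \eqref{finite}, we see that $\psi_\sigma$ is a local diffeomorphism, and that $R_\sigma$ and $\Gamma_\sigma$ are the maps $R$ and $\Gamma$ of the frame $\mathcal F_\sigma$. By Lemma \ref{speed}, this frame converges smoothly to the admissible frame $\mathcal F_0$ as $\sigma\to0$, uniformly in $p$. Thus $(\psi_\sigma,G_\sigma)$ is a degeneration.

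It remains to prove transversality on a simplex $\Delta$ of $A$. We have $r_{i,0}=1$ if and only if $\rho_i=0$. So we must show that the frame $\mathcal F_0(u,p)$ satisfies
\[\D_p(\psi_0(u))\cap N_S=0\qquad\text{for }S=\{i\mid\rho_i(s_i,\zeta,p)=0\}.\]
Suppose that this fails for a sequence of points $(u,p)\in\Delta\times P$ and of choices in which $\ell_i\to\infty$ for all $i$ with $\St_i\cap\Delta\ne\emptyset$. After passing to a subsequence, the set $S$ and the walls containing the $s_i$, $i\in S$, are constant, and $(u,p,s)$ converges to a configuration.

Since $\zeta-z(u)\to0$, all vertices in $S$ are active for this configuration. The differences \eqref{close} tend to zero, and $r_{i,0}-\bar r_i(s_i)=O(1/\ell_i)$. Hence the frames $\mathcal F_0(u,p)$ converge to the frame of the limit configuration. That frame satisfies $\D_p(\Pi(q))\cap N_S=0$ by Proposition \ref{general}. As this is an open condition, we reach a contradiction.
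\end{proof}

\section{The $h$-principle for Dirac structures}\label{hp}

We need one standard fact about open manifolds (\cite{EM}, 4.3.1). If $V$ is open, then some smooth triangulation of $V$ has a subcomplex $A$ of positive codimension with the following property. For every neighborhood $U$ of $A$, there is an isotopy of embeddings $g_t:V\to V$ with $g_0=\Id$ and $g_1(V)\subseteq U$.

We can now prove our main theorem. A superscript $\T^k$ denotes the subspace of structures that are invariant under the translations of the torus.

\begin{theorem}\label{main}
\begin{enumerate}
\item For every open manifold $V$, the inclusion
\[\Int(V)\hookrightarrow\Dir(V)\]
is a weak homotopy equivalence. Hence $\Int(V)$ has the weak homotopy type of $\Gamma(\operatorname O(TV))$.
\item For every manifold $M$ and every $k\geq1$, the inclusion
\[\Int(M\times\T^k)^{\T^k}\hookrightarrow\Dir(M\times\T^k)^{\T^k}\]
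is a weak homotopy equivalence. Hence the first space has the weak homotopy type of $\Gamma(\operatorname O(TM\oplus\R^k))$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $(\D_p)_{p\in P}$ be a continuous family in the larger space, with $\D_p$ integrable for $p\in\partial P$. It suffices to deform it to a family of integrable structures, through families that are integrable over $\partial P$.

In the first case, apply Proposition \ref{exist} with $M=V$, $k=0$ and $A$ as above. Proposition \ref{limit} provides a neighborhood $U$ of $A$ and Dirac structures $\D_p^\sigma$ on $U$. Choose an isotopy $g_t$ for $U$. Follow first the path $g_t^*\D_p$, with $t$ going from $0$ to $1$, and then the path $g_1^*\D_p^\sigma$, with $\sigma$ going from $1$ to $0$. The final family is integrable, and the whole path is integrable whenever $\D_p$ is.

In the second case, view the $\D_p$ as $\R^k$-invariant Dirac structures on $V=M\times\R^k$. Since $k\geq1$, we can take $A=M$. By \eqref{equiv}, the maps $R_\sigma$ and $\Gamma_\sigma$ and the subspaces $\D_p(\psi_\sigma(u))$ are unchanged when $u$ is translated. Hence $U=V$, and all $\D_p^\sigma$ are $\R^k$-invariant. They descend to $M\times\T^k$ and give the required deformation.

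The descriptions by gauge groups follow from \eqref{gauge}.
\end{proof}

\begin{remark}
The argument has two limits, and we make no claim beyond them.
\begin{enumerate}
\item On a closed manifold with $k=0$, we would have to take $\dim A=n$. The proof of Proposition \ref{general} would then involve $n-1$ parameters, which is one too many.
\item The scaling of covectors changes a bracket twisted by a closed $3$-form. The first part of the theorem carries over to exact twists, by adding a primitive. We do not know whether it holds for twists that are not exact.
\end{enumerate}
\end{remark}

\section{Deformation classes, foliations and Dirac homogeneous spaces}\label{appl}

Let $\D$ be a Dirac structure on an $n$-dimensional manifold $V$. Choose a vector bundle $\nu$ such that $TV\oplus\nu$ is trivial, and extend the automorphism of $TV$ given by \eqref{gauge} by the identity of $\nu$. This defines a class
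\[[\D]\in[V,\operatorname O]=KO^{-1}(V),\]
which depends only on the homotopy class of $\D$ and vanishes for Poisson structures.

\begin{corollary}
Let $V$ be open. Every Dirac structure on $V$ is homotopic to an integrable one, which is unique up to deformation equivalence. If $V$ has the homotopy type of a complex of dimension at most $n-2$, then $\D\mapsto[\D]$ is a bijection from the set of deformation classes of integrable Dirac structures onto $KO^{-1}(V)$.
\end{corollary}

\begin{proof}
The first statement is Theorem \ref{main} on the level of path components. The second one follows by obstruction theory, since the inclusion $\operatorname O(n)\to\operatorname O$ is $(n-1)$-connected.
\end{proof}

For closed manifolds we obtain a stable classification. We write $\D\times\T^k$ for the product of $\D$ with the zero Poisson structure on $\T^k$.

\begin{corollary}
Let $\D_0$ and $\D_1$ be integrable Dirac structures on a closed manifold $M$.
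\begin{enumerate}
\item If $\D_0$ and $\D_1$ are homotopic in $\Dir(M)$, then $\D_0\times\T^1$ and $\D_1\times\T^1$ are deformation equivalent.
\item The structures $\D_0\times\T^2$ and $\D_1\times\T^2$ are deformation equivalent if and only if $[\D_0]=[\D_1]$ in $KO^{-1}(M)$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first claim follows from the second part of Theorem \ref{main}. The same part gives sufficiency in the second claim, because $\pi_0\Gamma(\operatorname O(TM\oplus\R^2))=KO^{-1}(M)$ by obstruction theory. For necessity, note that $[\D_i\times\T^2]$ restricts to $[\D_i]$ on $M$.
\end{proof}

A subbundle $\mathcal F\subseteq TV$ defines the Dirac structure $\mathcal F\oplus\mathcal F^\circ$, which is integrable exactly when $\mathcal F$ is involutive. The theorem shows that the invariants of foliations which go beyond the homotopy class of the plane field are lost once one may pass through Dirac structures.

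\begin{corollary}
Two foliations of an open manifold with homotopic tangent plane fields are joined by a path of integrable Dirac structures.
\end{corollary}

We return to the setting of \cite{Jotz}. Let $(G/H,\D)$ be a Dirac homogeneous space of a Dirac Lie group $G$, and let $\lie D\subseteq\lie g\times\lie g^*$ be the Lagrangian subspace that corresponds to it. By Section 4 of that paper, the characteristic distribution $\mathsf{G_0}=\D\cap T(G/H)$ is the $G$-invariant subbundle defined by $(\lie D\cap\lie g)/\lie h$.

\begin{corollary}
Let $G$ be a connected Lie group and $H$ a closed connected subgroup such that $G/H$ is not compact. Consider two integrable Dirac homogeneous structures on $G/H$, possibly for different Dirac Lie group structures on $G$.
\begin{enumerate}
\item They are deformation equivalent if and only if the orthogonal automorphisms of $T(G/H)$ equal to $-1$ on their characteristic distributions and to $1$ on the orthogonal complements are homotopic in $\Gamma(\operatorname O(T(G/H)))$.
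\item For $H=\{e\}$, they are deformation equivalent if and only if the two numbers $\dim(\lie D\cap\lie g)$ have the same parity.
\end{enumerate}
\end{corollary}

\begin{proof}
Since $\mathsf{G_0}$ has constant rank, there is a bivector field $\pi$ with
\[\D=\{(v+\pi^\sharp\xi,\xi)\mid v\in\mathsf{G_0},\ \xi\in\mathsf{G_0}^\circ\}.\]
Scaling $\pi$ to zero is a homotopy in $\Dir(G/H)$ from $\D$ to $\mathsf{G_0}\oplus\mathsf{G_0}^\circ$. Under \eqref{gauge}, the latter corresponds to the automorphism in the statement. The first claim thus follows from Theorem \ref{main}.

For $H=\{e\}$, use a left invariant metric. The automorphism is then a constant map $G\to\operatorname O(\lie g)$, and its homotopy class is given by its determinant.
\end{proof}

The paths in this corollary are not required to consist of homogeneous structures. Hence the result does not depend on how the Lagrangian subalgebras are connected to each other in the double.

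\begin{example}
\begin{enumerate}
\item On $S^3\times\R^2$, the deformation classes of integrable Dirac structures are in bijection with $[S^3,\operatorname O]\simeq\mathbb Z/2\times\mathbb Z$. Exactly one of these infinitely many classes contains Poisson structures.
\item Let $G$ be a connected noncompact Lie group of dimension $n$, with maximal compact subgroup $K$. Then $\Int(G)$ has the weak homotopy type of the space of maps $K\to\operatorname O(n)$. The integrable Dirac Lie group structures on $G$, and all integrable homogeneous structures on $G$ for them, lie in the two components that contain constant maps.
\end{enumerate}
\end{example}

\end{document}
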